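\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Gromov-Witten Invariants of Singular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{them}[prop]{Theorem}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
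\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ev}{ev}

\begin{document}\sloppy
\maketitle

\begin{abstract}
Canonical, deformation invariant virtual fundamental classes are
constructed in every genus for a class of singular projective schemes,
smoothable or not. The class contains all local complete intersections
whose sheaf $\cT^1$ is globally generated, and allows determinantal and
Pfaffian singularities. Global generation cannot be weakened to nefness.
\end{abstract}

\subsection{Introduction}

For a smooth projective variety $V$, Behrend \cite[Theorem~6]{Be} used the
intrinsic normal cone \cite{BF} to construct classes
\[J(V,\tau,\beta)\in A_*(\Mb(V,\tau,\beta))\]
satisfying the five axioms of an orientation \cite[Definition~7.1]{BM}.
Smoothness is needed twice. It makes the obstruction theory perfect, and it
provides the Gysin map of the diagonal in the axiom on cutting edges.

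Here we replace smoothness by a weaker condition. The ground field $k$ has
characteristic zero, and $\cT^i_V$ are the tangent sheaves of Lichtenbaum
and Schlessinger. Call a projective Cohen-Macaulay scheme $V$ of pure
dimension $d$ {\em mild} if
\begin{itemize}
\item[(M1)] \'etale locally, $V$ is cut out by a regular sequence in a
$k$-scheme of finite type which is regular in codimension $d$;
\item[(M2)] $\cT^2_V=0$;
\item[(M3)] $\cT^1_V$ is generated by global sections.
\end{itemize}
The first two conditions are local. They hold for every local complete
intersection, reduced or not. They also hold if $V$ is reduced of embedding
codimension two and $d\le3$, or reduced and Gorenstein of embedding
codimension three and $d\le6$. In these cases (M1) follows from the
structure theorems of Hilbert-Burch and Buchsbaum-Eisenbud \cite{BE}, and
(M2) from \cite{He}. The singular locus of a mild scheme can have any
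dimension, and a mild scheme need not be smoothable (see \cite{PP}).

Our main result, Theorem~\ref{main}, is that every mild scheme has canonical
classes $J(V,\tau,\beta)$. They are Behrend's classes when $V$ is smooth,
and they commute with specialization in every flat family of mild schemes.
In particular, the virtual classes of all smoothings of $V$ have the same
limit, whichever components of the deformation space the smoothings lie on.
The axioms on products, forgetting tails and isogenies hold unchanged. The
other two hold once the tangent bundle and the diagonal are taken from a
substitute for the nearby smooth fibre.

One would like such a theorem for all local complete intersections, or at
least for those with nef $\cT^1$. Proposition~\ref{sharp} shows that both
statements are false, and that (M2) cannot be omitted either.

The construction goes as follows. Generators $\nu_1,\dots,\nu_r$ of
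$\cT^1_V$ determine formal deformations of the affine pieces of
$V\times\bA^r$. These are isomorphic on overlaps, but the isomorphisms need
not form a cocycle. The defect acts trivially on the special fibre of a
functorial resolution, so the resolved special fibres do glue. A general
fibre over $\bA^r$ is a logarithmically smooth scheme $X\to V$, and we push
its virtual classes forward to $V$. Most of the work is to show that every
system of local smoothings leads to the same classes.

\smallskip

Behrend's theorem has been extended to orbifolds \cite{AGV} and to mixed
characteristic \cite{Po}. The closest earlier work on singular targets is
that of Li \cite{Li}, Gross and Siebert \cite{GS}, and Abramovich and Chen
\cite{AC}, where the target is given with a smooth logarithmic structure.
Splitting theorems for logarithmic invariants are proved in \cite{HHS}.
Global generation of $\cT^1$ appears, with a hypothesis on the anticanonical
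bundle, in the smoothing theorems for normal crossing spaces
\cite{FFR,Fe}. Symplectic smoothings of normal crossing spaces are
constructed in \cite{FMZ}. We take from Abramovich and Wise \cite{AW} the
use of an obstruction theory relative to maps into an Artin fan. That vector
fields lift to a functorial resolution is well known \cite{GKK}, and
Lemma~\ref{unique} is a variant of the approximation arguments of Tougeron
and Elkik \cite{El}.

\subsection{Preliminaries on Maps to Artin Fans}

Chow groups and cohomology have rational coefficients. Notation for graphs
is that of \cite{BM,Be}. Thus $\MM(\tau)$ is the smooth stack of
$\tau$-marked prestable curves. We write $\rho$ for the projection of the
universal curve, glued along the edges of $\tau$. We often omit $\beta$,
meaning that all classes are taken at once. For cycles on Artin stacks and
virtual pullbacks see \cite{Kr,Ma}, or \cite{Kh}, which needs no condition
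on stabilizers. Virtual pullbacks are functorial and commute with proper
pushforward, flat pullback and Gysin maps.

Let $S$ be a smooth variety. Let $\cB\to S$ be an algebraic stack of finite
type with affine diagonal, which is an isomorphism over a dense open
$S^*\subset S$. The stack $\MM(\cB,\tau)$ of maps from $\tau$-marked
prestable curves to the fibres of $\cB\to S$ is algebraic \cite{HR}. Let
\[\KK(\tau)\subset\MM(\cB,\tau)\]
be the closure of the open substack $\MM(\tau)\times S^*$.

Let $\iota:E\to S$ be the inclusion of a rational point or of a smooth
locally closed curve, and let $V\to E$ be projective. A {\em $\cB$-model} of
$V$ is a projective morphism $\pi:X\to V$ with a smooth $E$-morphism
$\phi:X\to\cB_E$, such that some line bundle pulled back from $\cB$ is
$\pi$-ample. We write $T_X$ for the relative tangent bundle of $\phi$.

Let $\Mb(X,\tau,\beta)$ be the stack of stable maps to fibres of $X\to E$
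which have class $\beta$ in $V$, and for which all line bundles from $\cB$
have degree zero at every vertex. The last condition is open and closed, and
it holds on $\KK(\tau)$. It fixes the degree with respect to an ample bundle
on $X$, so $\Mb(X,\tau,\beta)$ is proper over $E$. There are morphisms
\[\Mb(V,\tau,\beta)\stackrel{p}{\longleftarrow}\Mb(X,\tau,\beta)
\stackrel{q}{\longrightarrow}\MM(\cB,\tau)_E,\]
where $p$ stabilizes the composition with $\pi$. The morphism $q$ exhibits
its source as an open substack of a stack of sections of a smooth morphism.
It therefore has the perfect obstruction theory $(R\rho_*f^*T_X)^\vee$, as
in \cite{AW}. Put
\[J(X)=p_*\,q^!\,\iota^![\KK(\tau)]\in A_*(\Mb(V,\tau)).\]

\begin{lem}\label{formal}
\begin{enumerate}
\item If $E$ is a curve and $s\in E(k)$, then $s^!J(X)=J(X_s)$. If $E$ is
open in $\bP^1$ and $V$ is a constant family, this class does not depend on
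$s$.
\item Let $E=\{s\}$, let $c\subset S$ be a smooth curve through $s$ which
meets $S^*$, and let $\cB^c\to c$ be the closure of $c\cap S^*$ in $\cB$.
Then the $\cB^c$-model $X\times_\cB\cB^c$ has the same class as $X$.
\item If $X$ is also a $\cB'$-model, and $\phi$ is induced by an \'etale
$S$-morphism $\cB'\to\cB$, then the two classes agree.
\end{enumerate}
\end{lem}
\begin{proof}
Part 1 holds because $s^!$ commutes with $p_*$ and $q^!$. For part 2, the
Gysin pullback of $[\KK(\tau)]$ to $c$ and the corresponding cycle for
$\cB^c$ agree over $c\cap S^*$. Their difference comes from finitely many
fibres, so $s^!$ kills it. For part 3, $\MM(\cB',\tau)\to\MM(\cB,\tau)$ is
\'etale, so it respects both $\KK(\tau)$ and the obstruction theory.
\end{proof}

The stacks we need are the following. Let $B=\sum B_j$ be a simple normal
crossing (snc) divisor on $S$, and let $(a_{ij})$ be a matrix of
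non-negative integers with $l$ rows, none of them zero. Let $\cA\to S$
classify line bundles with sections $(L_i,x_i)$, $1\le i\le l$, together
with isomorphisms
\[\textstyle\bigotimes_i(L_i,x_i)^{\otimes a_{ij}}\cong(\cO(B_j),1).\]
Then $\cA\to S$ is an isomorphism over $S-B$. Moreover $\cA$ is smooth over
$[\bA^l/\mathbb G_m^l]$, with relative tangent bundle $T_S(-\log B)$. An
$S$-scheme with effective Cartier divisors $D_i$, on which $B_j$ pulls back
to $\sum_i a_{ij}D_i$, maps to $\cA$. Omitting an empty $D_i$, or splitting
one into disjoint parts, does not affect our classes, by
Lemma~\ref{formal}(3).

\subsection{Local Smoothings}

In this section $S$ is a smooth curve or surface, $S_0$ an effective divisor
on $S$ with local equation $\eps$, and $B$ an snc divisor. If $S$ is a
curve, $S_0=B$ is a rational point $0$. If $S$ is a surface, $B$ is the
union of the support of $S_0$ with one or two disjoint smooth curves $c_j$,
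each meeting $S_0$ in a single reduced point. The singular points of $B$ are
called {\em corners}, and are assumed to be rational.

Let $V\to S_0$ be flat and projective, with Cohen-Macaulay fibres of pure
dimension $d$. Put $Z=V\times\bA^m$. A {\em local smoothing} $\fs$ of $V$,
with $m$ parameters, consists of
\begin{itemize}
\item a finite affine open cover $(U_\lambda)$ of $Z$,
\item flat formal deformations $\Spf C_\lambda$ of the $U_\lambda$ over the
completion of $S$ along $S_0$,
\item isomorphisms of deformations $g_{\lambda\mu}$ over
$U_\lambda\cap U_\mu$.
\end{itemize}
We require that, away from $S_0$, the {\em charts} $\Spec C_\lambda$ and
their restrictions to the $c_j$ be regular in codimension $d$. There is no
cocycle condition, and the projection to $\bA^m$ is given only on $Z$.

The charts are excellent and Cohen-Macaulay. Passing to a smaller affine
open subset of $Z$ gives a regular morphism of charts, so we may refine the
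cover freely. Since the characteristic is zero, an automorphism of a
deformation has the form $\exp(\eps\zeta)$ for an $S$-derivation $\zeta$. In
particular
\[g_{\kappa\lambda}g_{\lambda\mu}g_{\mu\kappa}
=\exp(\eps\zeta_{\kappa\lambda\mu}).\]

Call an open set $\Omega\subset S_0\times\bA^m$ {\em large} if it is dense
and meets the fibre over each corner. A {\em resolution} $\fa$ of $\fs$
consists of a large $\Omega$ and, after restricting $\fs$ to the preimage of
$\Omega$, of ideals $\fa_\lambda\subset C_\lambda$ containing a power of
$\eps$, such that
\begin{itemize}
\item the $\fa_\lambda$ correspond under the $g_{\lambda\mu}$ and are stable
under the $\zeta_{\kappa\lambda\mu}$;
\item their blow-ups are regular, and on them the preimage of $B$ has snc
support.
\end{itemize}
Let the $D_i$ be the components of this preimage which lie over $S_0$,
together with the strict transforms $D_{c_j}$ of the fibres over the $c_j$.
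Each $D_{c_j}$ is regular, because two of its components could meet only
over $S_0$, which the snc condition forbids. So $\fa$ restricts to a
resolution of $\fs|c_j$, whose blow-up is $D_{c_j}$.

\begin{lem}\label{glue}
The fibres over $S_0$ of the blow-ups glue to a scheme $D$, projective over
$Z|\Omega$, with a morphism $D\to\cA_{S_0}$. A product of powers of the
$L_i$ is relatively ample.
\end{lem}
\begin{proof}
The $g_{\lambda\mu}$ lift to the blow-ups. An $S$-derivation $\zeta$ which
preserves $\fa$ acts on the Rees algebra, so it lifts as well. The lift
kills the equation of $B$, and is therefore tangent to each $D_i$. Hence
$\exp(\eps\zeta)$ acts as the identity on $\cO/\eps$ and on each
$\cO(-D_i)/\eps$. This is the cocycle condition for the fibres and for the
line bundles with sections on them. The irreducible components of $D$ label
the $D_i$ consistently. Finally $\fa\cO=\cO(-\sum n_iD_i)$ is relatively
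ample.
\end{proof}

We use the following theorem of Temkin \cite[Theorem~1.1.6]{Te}. Let a
noetherian quasi-excellent $\mathbb Q$-scheme be given with a finite ordered
set of effective Cartier divisors. There is a sequence of blow-ups after
which the scheme is regular and the total transform of the divisors has snc
support. The centres lie over the locus where the scheme is singular or the
divisors are not snc. The sequence commutes with regular morphisms, up to
empty blow-ups.

\begin{lem}\label{exist}
After a sequence of blow-ups of corners of $S$, the local smoothing $\fs$
has a resolution which is stable under all $S$-derivations.
\end{lem}
\begin{proof}
In each chart let $\Sigma$ be the closure of the set of points, not over
$S_0$, at which the chart or its restriction to some $c_j$ is singular. The
sets $\Sigma\cap Z$ glue. Let $\Omega$ be the complement of their image in
$S_0\times\bA^m$. If $S$ is a curve, then $\dim(\Sigma\cap Z)<m$, so
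$\Omega$ is large.

If $S$ is a surface, then $\dim(\Sigma\cap Z)\le m$. So $\Omega$ is large
unless $\Sigma\cap Z$ has an $m$-dimensional component over a corner. Such a
component is a divisor on a component $\Sigma_1$ of $\Sigma$ of dimension
$m+1$, and $\Sigma_1$ does not lie over $B$. The normalizations of the
$\Sigma_1$ have finitely many discrete valuations $v$ centred at these
divisors. If $y_1y_2$ is the equation of $B$ at the corner, blow up corners
until all the rays $(v(y_1),v(y_2))$ correspond to exceptional curves. Then
no $v$ is centred at a corner. The fibres of the strict transform of
$\Sigma$ embed into those of $\Sigma$, so a remaining bad component would
give one of the same valuations. Hence $\Omega$ has become large.

Restrict to $\Omega$. Now $\Sigma$ is empty, because $\eps$ lies in the
Jacobson radical of each $C_\lambda$. Apply Temkin's theorem to the disjoint
union of the charts, with the pullbacks of the $B_j$. The centres lie over
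$S_0$. They correspond under the $g_{\lambda\mu}$, since the two maps from
the disjoint union of the overlaps are regular and surjective. If $\zeta$ is
an $S$-derivation of a chart $C$, the inclusion and $\exp(y\zeta)$ are
regular maps $C\to C[[y]]$ which pull back the $B_j$ in the same way. So
$\exp(y\zeta)$, and hence $\zeta$, preserves the successive centres. A
composite of blow-ups is the blow-up of one ideal, formed from the centres
by products and direct images. If we use the same exponents on all charts,
this ideal inherits both properties.
\end{proof}

Let $S$ be a curve. We call the resolution just constructed {\em canonical}.
By the proof of Lemma~\ref{glue}, its scheme $D$ does not depend on the
$g_{\lambda\mu}$.

To obtain models we need a smoothness criterion, which holds for curves and
surfaces alike. Let $x\in D$ be a closed point, and $Y$ the stratum of
$\sum D_i$ containing it. The logarithmic tangent space of the blown-up
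chart at $x$ is an extension of $T_xY$ by the span of the fields
$x_i\partial/\partial x_i$ for which $x\in D_i$. By the Jacobian criterion
in the complete local ring, $D\to\cA_{S_0}\times\bA^m$ is smooth at $x$ if
\begin{equation}\label{jac}
\text{the logarithmic tangent space surjects onto }
T_S(-\log B)\oplus T_{\bA^m}.
\end{equation}
The field $x_i\partial/\partial x_i$ maps to
$(\sum_ja_{ij}\,y_j\partial/\partial y_j,\,0)$, where $y_j$ is an equation
of $B_j$.

For general $a\in\bA^m(k)$ all strata are smooth over $\bA^m$ along their
fibres over $a$. If $S$ is a curve, (\ref{jac}) then holds along $X=D_a$, so
$X$ is an $\cA$-model of $V$ with $T_X$ of rank $d$. Pushing forward the
divisor of $\eps$ shows that $\pi_*[X]=[V]$. We put
\[J(\fs,\fa)=J(D_a).\]
This does not depend on $a$. Indeed, join two choices by a line and apply
Lemma~\ref{formal} to $\cA\times\bA^1\to S\times\bA^1$.

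\begin{prop}\label{chain}
Let $S$ be a surface and $\fa$ a resolution of $\fs$. Let $E\subset S_0$ be
a connected union of rational components, over which $V$ is a constant
family. Assume that $c_0$ meets $E$.
\begin{enumerate}
\item If $c_1$ meets $E$, then $J(\fs|c_0,\fa)=J(\fs|c_1,\fa)$.
\item Let $T$ be another component of $S_0$, meeting $E$ at a point $0$.
Assume that near the generic point $\eta$ of $T$ the pair $(S,S_0)$ is
$(T\times\bA^1,T\times0)$, so that $\fs$ induces a local smoothing
$\fs_\eta$ of $V_\eta$ over the field $k(T)$. Then $J(\fs_\eta,\fa)$
specializes at $0$ to $J(\fs|c_0,\fa)$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose $a$ general. Then the strata are smooth over $\bA^m$ along their
fibres $Y_a$, and $\Omega$ contains all of $S_0\times a$ except for finitely
many points which are not corners. We determine where (\ref{jac}) fails on
$X=D_a$.

If $Y$ lies over the smooth part of $B$, say in $B_1$, it fails at the
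critical points of $Y_a\to B_1$. There are finitely many critical values,
and they are not corners.

Suppose that $Y$ lies over a corner $y_1=y_2=0$. If the vectors
$(a_{i1},a_{i2})$ with $Y\subset D_i$ span $\mathbb Q^2$, then (\ref{jac})
holds. Otherwise they are multiples of one primitive vector $(e_1,e_2)$ with
positive entries. Then $h=y_1^{e_2}/y_2^{e_1}$ is a unit on $\cA$ near the
image of $Y$, and (\ref{jac}) fails at the critical points of $h|Y_a$. Again
there are finitely many critical values.

Blow up corners to obtain $S'\to S$ on which each such $(e_1,e_2)$
corresponds to an exceptional curve. Near the image of $Y$ the rational map
from $\cA$ to $S'$ is then a morphism. It sends $x\in Y$ to the point with
coordinate $h(x)\ne0,\infty$ on that curve, which is not a corner.

The stack $\cA$ is isomorphic to $S$ over $S-S_0$. Let $\cB$ be the closure
of $S-S_0$ in $\cA\times_SS'$, and let $X'=X\times_\cA\cB$. We have shown
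that $X'$ is a $\cB$-model over each component of the preimage of $S_0$,
once finitely many points other than corners are deleted. The preimage of
$E$ remains connected after this deletion. By Lemma~\ref{formal}(1), the
class $J(X'_s)$ is the same at all its corners $s$.

Let $s$ be the corner on the strict transform of $c_j$. The stack
$\cB^{c_j}$ is the divisor $x_{c_j}=0$ in $\cA$. Eliminating $L_{c_j}$ by
means of the isomorphism attached to $c_j$ identifies it with the stack over
$c_j$ defined by the divisors $D_i\cap D_{c_j}$. So
$J(X'_s)=J(\fs|c_j,\fa)$ by Lemma~\ref{formal}(2), which proves part 1. For
part 2, apply Lemma~\ref{formal}(1) to the strict transform of $T$. Over its
generic point, $X'$ is the model defining $J(\fs_\eta,\fa)$.
\end{proof}

\begin{prop}\label{indep}
If $S$ is a curve, $J(\fs,\fa)$ does not depend on $\fa$.
\end{prop}
\begin{proof}
Let $\fa_0,\fa_1$ be resolutions, which we may take over the same $\Omega$.
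Pull $\fs$ back to $S\times\bA^1$, with coordinate $y$ on $\bA^1$, and let
$c_j=\{y=j\}$. Blow up the ideal
\[(\fa_0+(y))\cdot(\fa_1+(y-1)).\]
The strict transform of the fibre over $c_j$ is the blow-up of $\fa_j$. Up
to completion, it has a neighbourhood which is the total space of a line
bundle over it, with fibre coordinate $(y-j)/f$ for a local generator $f$ of
$\fa_j$. This neighbourhood is regular, with snc boundary.

Now apply Temkin's theorem twice, first with no divisors and then with the
components of the preimage of $B$, labelled as in Lemma~\ref{glue}. The two
neighbourhoods are not changed. As in Lemma~\ref{exist}, the result is a
resolution. Proposition~\ref{chain}(1) gives the claim.
\end{proof}

We may thus write $J(\fs)$. Using the canonical resolution, we see that
$J(\fs)$ depends only on the local isomorphism classes of the charts over a
dense open subset of $\bA^m$, and that $J(\fs\times\bA^r)=J(\fs)$.

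\subsection{The Virtual Fundamental Classes}

We begin with some local algebra. Let $P=\Lambda[x_1,\dots,x_n]$, where
$\Lambda$ is $k$ or the ring of a smooth affine curve, or let
$P=k[x_1,\dots,x_n][[z]]$ and $\Lambda=k[[z]]$. For a $\Lambda$-flat
quotient $A=P/\fj$ put
\[\textstyle T^1(A)=\Hom(\fj,A)\big/\sum_lA\,\partial/\partial x_l,\qquad
T^2(A)=T^2(A/P,A).\]
An {\em unfolding} of $A$ is a quotient $R=P[[u_1,\dots,u_r]]/\fJ$, flat
over $\Lambda[[u]]$, with $R/(u)=A$. Its linear terms are classes
$\nu_1,\dots,\nu_r\in T^1(A)$. If $T^2(A)=0$, there are no obstructions. So
any classes occur, and any unfolding can be enlarged by new variables with
prescribed classes.

If $z$ is a local parameter of $\Lambda$ and $T^2(A/z)=0$, the long exact
sequence of multiplication by $z$ and Nakayama's lemma show that $T^2(A)$
vanishes near $z=0$, and that $T^1(A)/z=T^1(A/z)$.

\begin{lem}\label{unique}
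Let $\fJ$ and $\fJ'$ define unfoldings of $A$ with the same classes $\nu_j$.
Let $0\ne b\in\Lambda$ satisfy $bT^1(A)\subset\sum A\nu_j$. After the base
change $u=b^2v$ there is a $\Lambda$-automorphism of $P[[v]]$ carrying $\fJ$
to $\fJ'$, such that
\[x\mapsto x \bmod b(v),\qquad v\mapsto v\bmod b(v)^2.\]
\end{lem}
\begin{proof}
A substitution $x\mapsto x+\sum g_ju_j$ makes the ideals agree modulo
$(u)^2$. After the base change they agree modulo $b^4(v)^2$. Suppose that
they agree modulo $b^4(v)^e$, where $e\ge2$. Lift a vector $f$ of generators
of $\fj$ to vectors $F,F'$ of generators of $\fJ,\fJ'$ with
\[F'\equiv f+b^2\textstyle\sum\nu_j(f)v_j\bmod b^4(v)^2,\qquad
F'\equiv F+b^4\delta(f)\bmod b^4(v)^{e+1}.\]
By flatness, $\delta$ defines a form of degree $e$ in $v$ with coefficients
in $\Hom(\fj,A)$. Write
$b\delta=\sum h_j\nu_j+\sum g_l\,\partial/\partial x_l$, with forms
$h_j,g_l$ of degree $e$ over $P$. Let $\theta$ be the substitution
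$v\mapsto v+bh$, $x\mapsto x+b^3g$. For some matrix $M$ of forms of degree
$e$ we get
\[\theta F\equiv F+b^4\delta(f)+b^3Mf\equiv(1+b^3M)F'\bmod b^4(v)^{e+1}.\]
Thus $\theta\fJ$ and $\fJ'$ agree modulo $b^4(v)^{e+1}$. Since $\theta$
preserves the ideal $(v)$, the quotient by $\theta\fJ$ is again flat. The
substitutions converge $v$-adically.
\end{proof}

We will also use the following remark. Let $R$ be an excellent
Cohen-Macaulay ring and $u$ a regular sequence in its Jacobson radical.
\begin{equation}\label{codim}
\text{If $R/(u)$ is regular in codimension $d$, then so is $R$.}
\end{equation}
Indeed, a component of the singular locus of codimension $e$ meets
$\Spec R/(u)$ in codimension at most $e$, and $R/(u)$ is singular along the
intersection.

\begin{lem}\label{regular}
Let $U=\Spec A$ be open in a mild scheme of dimension $d$. An unfolding $R$
of $A$ whose classes generate $T^1(A)$ is regular in codimension $d$.
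\end{lem}
\begin{proof}
By excellence the question is \'etale local on $U$. Completing the scheme in
(M1), we may assume that there is an unfolding $Q$, in variables $u'$, which
is regular in codimension $d$. Enlarge $Q$ by variables $u$ having the
classes $\nu$ of $R$. The result $Q'$ is regular in codimension $d$, by
(\ref{codim}). Since the $\nu_j$ generate, a substitution $u\mapsto u+Mu'$
with $M$ a matrix over $P$ turns its classes into $(\nu,0)$. So
$Q'\cong R[[u']]$, by Lemma~\ref{unique} with $b=1$.
\end{proof}

\begin{prop}\label{all}
A mild scheme $V$ has a local smoothing, and $J(\fs)$ is the same for all
its local smoothings $\fs$.
\end{prop}
\begin{proof}
Choose global sections $\nu_1,\dots,\nu_r$ generating $\cT^1_V$. On an
affine cover of $V$ choose unfoldings $R_\lambda$ with these classes. As
charts take the $t$-adic completions of
\[R_\lambda[t,w_1,\dots,w_r]/(u-tw).\]
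They deform the open subsets $U_\lambda\times\bA^r$ of $V\times\bA^r$ over
$k[[t]]$. Inverting $t$ in the displayed ring gives $R_\lambda[t^{\pm1}]$,
so by Lemma~\ref{regular} the charts are regular in codimension $d$ away
from $t=0$. On overlaps Lemma~\ref{unique}, with $b=1$, gives isomorphisms
with $u\mapsto(1+M)u$, where $M$ has entries in $(u)$. Extend them by
$w\mapsto(1+M)w$. They are then the identity modulo $t$. This defines a
local smoothing $\fs_\nu$.

Now let $\fs$ be any local smoothing, over $k[[z]]$, with $m$ parameters and
charts $A_\lambda$. Lift the $\nu_j$ to $T^1(A_\lambda)$, which they then
generate, and choose unfoldings $R_\lambda$ of $A_\lambda$ with these
classes. On an overlap, two choices of lifts are related by a substitution
$u\mapsto(1+zM)u$. So by Lemma~\ref{unique} the transition maps of $\fs$
lift to $k[[z]]$-isomorphisms of the unfoldings, with $u\mapsto u$ modulo
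$(u)(u,z)$.

Let $S$ be the blow-up of the $(z,t)$-plane at the origin, and $S_0$ the
exceptional curve. Let $c_0$ and $c_1$ be the strict transforms of $z=0$ and
$t=z^N$, where $N$ is chosen below. Putting $u=tw$ and completing along
$S_0$, we obtain charts and transition maps for
$V\times S_0\times\bA^{m+r}$ as before.

By Lemma~\ref{unique}, the charts over $c_0$ are locally isomorphic to those
of $\fs_\nu\times\bA^m$. For the same reason $R_\lambda/z$ is regular in
codimension $d$, and so is $R_\lambda$ by (\ref{codim}). This gives the
required regularity where $t\ne0$, also over $c_0$ and $c_1$. Where $t=0$
and $z\ne0$ it follows from that of $A_\lambda$. So we have a local
smoothing $\fs'$ over $S$. Lemma~\ref{exist} and Propositions~\ref{chain}
and~\ref{indep} give
\[J(\fs_\nu)=J(\fs'|c_0)=J(\fs'|c_1).\]

Restrict to a dense open subset of $\bA^m$ over which the $A_\lambda[1/z]$
are regular. By the Jacobian criterion some $b=z^e$ kills all the
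$T^1(A_\lambda)$. After the base change $u=bu'$ the classes of $R_\lambda$
vanish. After the further base change $u'=b^2v$, Lemma~\ref{unique}
identifies it with the trivial unfolding. Take $N=3e+1$, so that $v=zw$ on
$c_1$. Then the charts of $\fs'|c_1$ are isomorphic, as deformations, to
those of $\fs\times\bA^r$. Hence $J(\fs'|c_1)=J(\fs)$.
\end{proof}

For a mild scheme $V$ we define $J(V)$ to be this common class. Its
components are denoted by $J(V,\tau,\beta)$. Let $\pi:X\to V$ be a model
obtained from the canonical resolution of a local smoothing.

\begin{them}\label{main}
For mild projective schemes $V$ the classes
$J(V,\tau,\beta)\in A_*(\Mb(V,\tau,\beta))$ have the following properties.
\begin{enumerate}
\item On the open substack of maps to the smooth locus of $V$, the class is
the virtual fundamental class of \cite{Be}. If $V$ is Gorenstein, it has
pure dimension
\[\chi(\tau)(d-3)-\beta(\tau)(\omega_V)+\#S_\tau-\#E_\tau.\]
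\item Let $\cV\to T$ be a flat projective family over a smooth curve, and
let $0\in T(k)$. If $\cV_0$ and the generic fibre $\cV_\eta$ are mild, then
$J(\cV_\eta)$ specializes to $J(\cV_0)$.
\item Axioms II, IV and V of an orientation hold. Axiom I holds in the form
\[J(V,\tau,0)=(\pi\times1)_*\bigl(c_{g(\tau)d}(T_X\boxtimes R^1\rho_*\cO)
\cdot[X\times\Mb(\tau)]\bigr).\]
\item Let $k=\mathbb C$. There are a finite-dimensional graded
$H^*(V)$-algebra $\cH$, with a trace whose pairing is perfect, and linear
maps
\[J(V,\tau,\beta;\,\cdot\,):\cH^{\otimes S_\tau}\longrightarrow
H_*(\Mb(V,\tau,\beta))\]
which send a class $\alpha$ coming from $H^*(V)^{\otimes S_\tau}$ to
$\ev^*\alpha\cap J(V,\tau,\beta)$. They satisfy all five axioms. In Axiom
III the class of the diagonal is the inverse $\Delta\in\cH\otimes\cH$ of the
pairing.
\end{enumerate}
If $V$ is smooth, then $X=V$ and $\cH=H^*(V)$.
\end{them}
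\begin{proof}
Over the smooth locus of $V$ the map $\pi$ is an isomorphism, and $\phi$
lands in the locus where $\cA\to S$ is \'etale. There
$\MM(\cA,\tau)\to\MM(\tau)\times S$ is \'etale, and our definition is that
of \cite{Be}. Let $V$ be Gorenstein. The relative dualizing sheaf of a chart
is then invertible, and away from $S_0$ it equals the relative logarithmic
canonical sheaf of the resolution. This identification commutes with the
$g_{\lambda\mu}$, so
$\det T_X^\vee\cong\pi^*\omega_V\otimes\bigotimes L_i^{k_i}$ for some
integers $k_i$. Hence $f^*T_X$ has degree $-\beta(\tau)(\omega_V)$, and
Riemann-Roch gives the dimension.

For part 2 we may shrink $T$ around $0$. So let $T$ be affine, let $z$ be an
equation of $0$, and assume $\cT^2_{\cV/T}=0$. Choose global sections
$\nu_1,\dots,\nu_r$ of $\cT^1_{\cV/T}$ which generate it on $\cV_\eta$, and
hence, after shrinking, outside $\cV_0$. On an affine cover of $\cV$ choose
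unfoldings $R_\lambda$ with these classes.

Let $\Sigma_\lambda$ be the union of the components of codimension at most
$d$ of the singular locus of $R_\lambda$. By Lemma~\ref{regular} over
$k(T)$, it misses $\cV_\eta$. After shrinking, it meets $\cV$ only in
$\cV_0$, so that $z^e\in(u)$ on $\Sigma_\lambda$ for some $e$. Choose
$e\ge1$ so large that this holds for all $\lambda$, and that $b=z^e$ kills
the quotient of $\cT^1_{\cV/T}$ by the $\nu_j$.

Put $S=T\times\bA^1$, $S_0=\{zt=0\}$ and $c_0=\{t=1\}$. As charts take the
$zt$-adic completions of
\[R_\lambda[t,w]/(u-b^2tw).\]
Lemma~\ref{unique}, with $v=tw$, provides transition maps which are the
identity modulo $zt$. On the preimage of $\Sigma_\lambda$ in a chart we have
$b\in(b^2t)$, and hence $b=0$. Before completion, the displayed ring and its
restriction to $c_0$ become $R_\lambda[1/z][t^{\pm1}]$ and $R_\lambda[1/z]$
away from $S_0$. So we have a local smoothing $\fs$ of $\cV\times_TS_0$.

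Apply Lemma~\ref{exist} and Proposition~\ref{chain}(2), with $E$ the
preimage of $\{z=0\}$. They show that $J(\fs_\eta)$ specializes to
$J(\fs|c_0)$. By Proposition~\ref{all} these classes are $J(\cV_\eta)$ and
$J(\cV_0)$.

Parts 3 and 4 are proved in the next section.
\end{proof}

As in \cite{BM}, pushing forward to $\Mb_{g,n}$ turns part 4 into a system
of Gromov-Witten classes on $\cH$. The algebra $\cH$ is built from $X$. We
do not address its dependence on that choice, which by
Proposition~\ref{all} does not affect the invariants with insertions from
$V$.

\subsection{Checking the Axioms}

Now $S$ is a curve and $\phi:X\to\cA_0$ is our model. Let
$K(\tau)=0^![\KK(\tau)]$, so that $J=p_*q^!K(\tau)$.

We first define the classes with insertions, for $k=\mathbb C$. Let $\psi$
be the nearby cycle functor. For a stack $\cY$ over $S$, smooth over $S-0$,
put $\Psi_\cY=\psi\mathbb Q$. Let $g:\cY'\to\cY$ be a morphism of such
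stacks, of relative dimension $e$ over $S-0$. The exchange maps
$g^*\psi\to\psi g^*$ and $\psi g^!\to g^!\psi$ give
\[g^*\Psi_\cY\longrightarrow\Psi_{\cY'},\qquad
[g]:\Psi_{\cY'}[2e]\longrightarrow g^!\Psi_\cY.\]
We use the standard compatibilities of exchange maps. The map $[g]$ is
linear over $g^*\Psi_\cY$. It is compatible with composition, with products,
and with base changes which are transversal over $S-0$. If $g$ is a base
change of this kind of a local complete intersection morphism, then the
composite of the two displayed maps is the Gysin transformation.

For $\MM(\cA,\tau)\to S$ we obtain a map to the dualizing complex,
\[\kappa_\tau:\Psi_{\MM(\cA,\tau)}\longrightarrow\omega[-2\dim\MM(\tau)],\]
which sends $1$ to the class of $K(\tau)$. Put
\[\Psi=\phi^*\Psi_\cA,\qquad\cH=H^*(X,\Psi).\]
The morphism $\cA\to S$ gives $\Psi[2d]\to\omega_X$, and so a trace $\int$
on $\cH$. Nearby cycles commute with Verdier duality and with external
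products \cite[4.2 and 4.7]{Il}. Since $\phi$ is smooth, $\Psi[d]$ is
self-dual. Thus the pairing $\int\alpha\alpha'$ is perfect.

The morphism $q$ is the truncation of a quasi-smooth derived stack of
sections, so it has a Gysin transformation \cite{Kh}. Omitting shifts, we
compose
\[\ev^*\Psi^{\boxtimes S_\tau}\longrightarrow q^*\Psi_{\MM(\cA,\tau)}
\stackrel{\kappa_\tau}{\longrightarrow}q^*\omega\longrightarrow
\omega_{\Mb(X,\tau,\beta)}.\]
Taking cohomology and applying $p_*$ defines $J(V,\tau,\beta;\alpha)$. On
classes from $V$ it has the stated value.

Axioms I, II, IV and V are checked below for $K(\tau)$. Each proof uses only
that passing to the limit commutes with a closed immersion, a product or a
Gysin pullback. By the compatibilities above, the same proofs apply to
$\kappa_\tau$, with $1$ inserted at a forgotten tail.

\subsubsection*{{\sc Axiom I.} Mapping to a point}

Let $\beta=0$, and let $|\tau|$ be connected and non-empty. A map in
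$\Mb(X,\tau,0)$ has degree zero on an ample bundle, so
$\Mb(X,\tau,0)=X\times\Mb(\tau)$. Consider the open substack of
$\MM(\cA,\tau)$ where each $L_i$ has degree zero on every irreducible
component. The Picard space of multidegree zero is separated, so the
constant maps $\cA\times\MM(\tau)$ form a closed substack of it. This
substack is reduced, and its part over $S-0$ is dense. It therefore
coincides with $\KK(\tau)$ there. The morphism $q$ factors through the
smooth morphism $X\times\Mb(\tau)\to\cA_0\times\MM(\tau)$, with obstruction
bundle $T_X\boxtimes R^1\rho_*\cO$. This gives the formula in
Theorem~\ref{main}(3).

\subsubsection*{{\sc Axiom II.} Products}

We have $\MM(\cA,\sigma\times\tau)=\MM(\cA,\sigma)\times_S\MM(\cA,\tau)$.
The stacks $\KK$ are flat over $S$, so
$\KK(\sigma\times\tau)=\KK(\sigma)\times_S\KK(\tau)$ and
$K(\sigma\times\tau)=K(\sigma)\times K(\tau)$. The obstruction theory of the
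product is the direct sum, and the axiom follows.

\subsubsection*{{\sc Axiom III.} Cutting edges}

Let $\delta:\cA\to\cA\times_S\cA$ be the diagonal. It is an isomorphism over
$S-0$, so we have a class
\[\gamma=[\delta](1)\in H^0(\cA_0,\delta^!(\Psi_\cA\boxtimes\Psi_\cA)).\]
The diagonal of $X$ factors as
\[X\stackrel{j}{\longrightarrow}X\times_{\cA_0}X\longrightarrow X\times X.\]
Here $j$ is a regular immersion of codimension $d$, and the second map is a
base change of $\delta$. The product of the class of $j$ with the pullback
of $\gamma$ is a class of $\Psi\boxtimes\Psi$ supported on the diagonal.
Let $\Delta\in\cH\otimes\cH$ be its image.

Let $\tau$ be obtained from $\sigma$ by cutting an edge. Then
$\delta':\MM(\cA,\sigma)\to\MM(\cA,\tau)$ is the base change of $\delta$ by
the evaluation map $e$ at the two new tails. Compatibility with composition
gives $\kappa_\sigma=\delta'^!(\kappa_\tau)\circ[\delta']$, and base change
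gives $[\delta'](1)=e^*\gamma$. By linearity,
\[\kappa_\sigma(\delta'^*(\,\cdot\,))=\kappa_\tau(\,\cdot\;e^*\gamma)\]
as maps of complexes on $\MM(\cA,\sigma)_0$.

On the other hand, $q_\sigma$ is the composite
\[\Mb(X,\sigma)\longrightarrow
\Mb(X,\tau)\times_{X\times X}(X\times_{\cA_0}X)\longrightarrow
\MM(\cA,\sigma)_0\]
of a base change of $j$ and a base change of $q_\tau$. This also holds for
the derived stacks, since a section over the glued curve is a section over
the cut curve with equal values at the two points. So the Gysin
transformation of $q_\sigma$ is the composite of those of $j$ and $q_\tau$.
If $i:\Mb(V,\sigma,\beta)\to\Mb(V,\tau,\beta)$ is the inclusion, we obtain
\[i_*J(V,\sigma,\beta;\alpha)=J(V,\tau,\beta;\alpha\otimes\Delta).\]

It remains to identify $\Delta=\sum\Delta'\otimes\Delta''$. Take for
$\sigma$ two tripods of class zero joined by an edge, with insertions
$\alpha,1$ on one and $1,\alpha'$ on the other. By Axioms I, II and IV, none
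of which depends on Axiom III, the degree of the last formula is
\[\int\alpha\alpha'=\sum\int\alpha\Delta'\int\Delta''\alpha'.\]
As the pairing is perfect, $\Delta$ is its inverse.

\subsubsection*{{\sc Axiom IV.} Forgetting tails}

Let $\tau$ be obtained from $\sigma$ by forgetting a tail at a vertex which
remains stable. Let $\mathcal C\to\MM(\tau)$ be the universal curve at that
vertex. The morphism $\mathcal C\to\MM(\sigma)$ is \'etale
\cite[Lemma~7]{Be}. The stack
$\mathcal C_\cA=\mathcal C\times_{\MM(\tau)}\MM(\cA,\tau)$ is the open
substack of $\mathcal C\times_{\MM(\sigma)}\MM(\cA,\sigma)$ on which the
$L_i$ have degree zero on the contracted component. So
$\mathcal C_\cA\to\MM(\cA,\sigma)$ is \'etale. Flat pullback commutes with
closures, so $K(\sigma)$ and $K(\tau)$ have the same pullback to
$\mathcal C_\cA$.

Now $\Mb(X,\sigma)$ is the pullback of $\mathcal C_\cA$ to $\Mb(X,\tau)$.
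Contracting a rational component on which $f$ is constant does not change
$R\rho_*f^*T_X$. Hence $q^!K(\sigma)$ is the flat pullback of $q^!K(\tau)$.
Finally,
\[\Mb(X,\sigma)\longrightarrow\Mb(X,\tau)\times_{\Mb(V,\tau)}\Mb(V,\sigma)\]
is a map of flat families of curves over $\Mb(X,\tau)$, of degree one onto
each component of each fibre. So $p_*$ commutes with the flat pullbacks, and
the axiom follows.

Suppose instead that a tripod is lost from a tail or an edge. Consider the
open substack of $\MM(\cA,\sigma)$ on which the curve of the tripod is
irreducible and the $L_i$ have degree zero on it. The map is constant on
that curve, so this substack is isomorphic to $\MM(\cA,\tau)$. The stacks of
stable maps and their obstruction theories are identified as well. A tripod
forming a connected component is covered by Axioms I and II, because
$\pi_*[X]=[V]$.

\subsubsection*{{\sc Axiom V.} Isogenies}

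Let $\Phi:\tau\to\sigma$ contract one edge. Then
$\MM(\cA,\tau)=\MM(\tau)\times_{\MM(\sigma)}\MM(\cA,\sigma)$. The classes
$\MM(\Phi)^![\KK(\sigma)]$ and $[\KK(\tau)]$ agree over $S-0$, so
$\MM(\Phi)^!K(\sigma)=K(\tau)$. Applying $q^!$ gives
\[\MM(\Phi)^!\bigl(q^!K(\sigma)\bigr)_\beta
=\sum_i\bigl(q^!K(\tau)\bigr)_{\beta_i},\]
where the $\beta_i$ run through the splittings of $\beta$. Splittings in $X$
for which one of the line bundles from $\cA$ has non-zero degree at a vertex
do not contribute, since they miss $\KK(\tau)$.

This is the analogue of \cite[Lemma~10]{Be}. In \cite{Be}, Axiom V is
deduced from that lemma, from Axiom IV, and from Propositions~8 and~9 there.
These two propositions concern only stacks of curves, and the deduction does
not involve the target. So Axiom V holds for the classes $q^!K$. The proper
maps $p$ commute with isogenies and with the maps to the stacks of stable
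curves, so it holds for $J$. Theorem~\ref{main} is proved.

\subsection{Counterexamples}

Let $k=\mathbb C$. In a family, we compare invariants after summing over all
curve classes with given degrees on line bundles which extend to the family.

\begin{prop}\label{sharp}
\begin{enumerate}
\item There is a normal projective threefold, with hypersurface
singularities along a curve, which has two smoothings with different
Gromov-Witten invariants.
\item There is a flat family of snc threefolds with nef $\cT^1$, over a
smooth connected curve, two members of which have smoothings with different
Gromov-Witten invariants.
\item There is a Gorenstein threefold satisfying {\rm(M1)} and {\rm(M3)}
which has two smoothings with different Gromov-Witten invariants.
\end{enumerate}
So no system of classes has properties 1 and 2 of Theorem~\ref{main} if
{\rm(M3)} is omitted or weakened to nefness, or if {\rm(M2)} is omitted.
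\end{prop}
\begin{proof}
Let $s$ be a section of a line bundle $L$ on a smooth projective surface
$Y$, and let $w$ be a section of $\cO_{\bP^1}(1)$ vanishing at $0$. In the
bundle of lines in $\cO(1)\oplus L$ over $Y\times\bP^1$, let $W(Y,L,s)$ be
the divisor of lines containing $(w,s)$. It varies in a flat family with
$(Y,L,s)$. For $s\ne0$ it is the blow-up of $Y\times\bP^1$ along $w=s=0$.
For a curve $\gamma$ in $Y$, we say that a curve in $W$ has class
$\tilde\gamma$ if its image in $Y$ is numerically equivalent to $\gamma$,
and it has degree zero on $\cO(1)$ and on the tautological bundle.

1. Let $Y=\mathbb F_2$, with negative section $\gamma$, and let $s$ have
divisor $2\gamma+f_1+f_2$ for two distinct fibres $f_i$. Then $W$ is a
hypersurface singular along one curve, hence normal.

Deform $Y$ to $\bP^1\times\bP^1$. The curves $\gamma+f_i$ deform to two
disjoint fibres of one ruling, so $W$ is smoothed. The class $\gamma$ is no
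longer effective, and the invariants of class $\tilde\gamma$ vanish.

Alternatively, keep $Y$ and move $\gamma+f_1+f_2$ to a smooth curve disjoint
from $\gamma$. This smooths $W$ too. The fibres of the exceptional divisor
have tautological degree $-1$. Its sections over $\gamma$ correspond to line
subbundles of $\cO\oplus\cO(-2)$, and all but one have negative degree. So
the stable maps of genus zero and class $\tilde\gamma$ are the rulings of
the strict transform of $\gamma\times\bP^1$. This surface has normal bundle
$\cO(-2,-1)$. The moduli space is thus $\bP^1$, with obstruction bundle
$\cO(-1)$, and the invariant is $-1$.

2. Let $E'\to E$ be a connected \'etale double cover of an elliptic curve.
Let $Y=(E'\times\bP^1)/\mathbb Z_2$, where the group acts on $\bP^1$ by
$x\mapsto-x$, and let $\gamma,\gamma'$ be the sections $x=0,\infty$. The
bundles $L_\xi=\cO(2\gamma)\otimes\xi$, for $\xi\in\Pic^0E$, are nef. The
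snc threefold $W(Y,L_\xi,0)$ has double locus $Y$ and $\cT^1=L_\xi$.

One $L_\xi$ has a section $s$ with divisor $\gamma+\gamma'$, and another has
a section with divisor $x^2=1$. In both cases scaling $s$ gives a smoothing
of $W(Y,L_\xi,0)$ to $(E'\times F)/\mathbb Z_2$. Here $F$ is
$\bP^1\times\bP^1$ blown up in two points, which the involution fixes in the
first case and exchanges in the second.

A stable map of genus one and class $\tilde\gamma$ has degree one over $E$,
and its pullback to $E'\times F$ has degree zero over $F$. So the moduli
space is the fixed locus of the involution on $F$, and the obstruction
bundle is its tangent bundle. The invariant is the Euler characteristic of
the fixed locus. By the Lefschetz formula it is $6$ in the first case and
$4$ in the second.

3. The threefolds $(\bP^1)^3$ and $\bP(T_{\bP^2})$ are arithmetically
Gorenstein in $\bP^7$, and both have the del Pezzo surface of degree six as
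a hyperplane section. As is well known, both therefore degenerate to the
cone over this surface. The cone satisfies (M1) and (M3), because its
singularity is isolated and smoothable. The two threefolds are homogeneous,
and have respectively three and two lines through a point.
\end{proof}

\end{document}
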